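\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[T1]{fontenc}
\usepackage[british]{babel}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\col}{col}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\Ex}{\mathbf{E}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bal}{\boldsymbol{\alpha}}
\newcommand{\ve}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
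\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}

\begin{document}

\title{Sieving generic linear recurrences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{11B37; 11N36, 11T23, 14G05}

\begin{abstract}
Almost all terms of a generic integer linear recurrence of large order are shown to be composite, and almost none to be a sum of two squares. No form of the Riemann hypothesis is assumed. The main step is to prove that such a sequence is equidistributed modulo $p$ for a set of primes whose lower density tends to $1$ with the order.
\end{abstract}


\maketitle

\tableofcontents

\section{Introduction}

The natural way to show that a sequence of integers contains few primes is to sieve it. For this one has to know, for many primes $p$ at once, how often the sequence visits a given residue class modulo $p$. Such information is easy to come by for the values of a polynomial. Our subject is integer sequences $(u_n)_{n\geq 0}$ which satisfy a linear recurrence
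\begin{equation}\label{eq:rec}
u_{n+d}+f_{d-1}u_{n+d-1}+\dots+f_0u_n=0,
\end{equation}
and here it is scarce. The period modulo $p$ is governed by the multiplicative orders of the roots of the characteristic polynomial
$$
F(X)=X^d+f_{d-1}X^{d-1}+\dots+f_0\in\ZZ[X].
$$
The classical exponential sum bounds, which are surveyed in \cite{EPSW}, give equidistribution once the period is appreciably larger than $p^{d/2+1}$. To guarantee this for a positive proportion of primes is a problem of the same kind as Artin's conjecture on primitive roots.

We shall see that for a typical recurrence of large order there is no need to decide whether the period is long. Large multiplicative orders can be handled by sum-product estimates, whereas small ones allow the problem to be lifted to characteristic zero. Either way one obtains enough information to run a sieve.

\subsection{Composite terms and prime divisors}

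\subsubsection{Hooley's problem}
One expects that a non-degenerate linear recurrence of exponential growth takes prime values only on a set of indices of density zero. Hooley \cite[Ch.~7]{Hoo} took up this question for sequences such as $2^n+5$, assuming GRH and a further hypothesis. J\"arviniemi and Ter\"av\"ainen \cite{JT} have treated $a^n-b$ under GRH and a consequence of the pair correlation conjecture. The unconditional results that we know in the literature rely on some special feature, such as the divisibility property of Lucas sequences, a covering system of congruences, or the polynomial coefficient in the Cullen numbers $n2^n+1$. We work with the following class, in which no such feature is assumed.

\begin{definition}
An integer sequence $(u_n)$ is a \emph{generic recurrence of order $d$} if it is not identically zero and satisfies \eqref{eq:rec}, where $F$ is irreducible with Galois group $A_d$ or $S_d$.
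\end{definition}

By Hilbert's irreducibility theorem, the condition on $F$ holds for $100\%$ of monic integer polynomials of degree $d$. Our first result settles the question for generic recurrences of every large order.

\begin{theorem}\label{thm:composite}
There is an absolute constant $d_0$ with the following property. Let $(u_n)$ be a generic recurrence of order $d\geq d_0$. Then there exists $\kappa>0$ such that
$$
\#\{n\leq N: |u_n|\text{ is not composite}\}\ll \frac{N}{(\log N)^{\kappa}}.
$$
More precisely, for all but $O(N/(\log N)^\kappa)$ indices $n\leq N$, at least $\kappa\log\log N$ primes divide $u_n$ exactly once.
\end{theorem}

The same constant $d_0$ will serve throughout the paper. It depends on the exponent in an estimate of Bourgain and Chang \cite{BC}, and we have not computed it. Our method says nothing about recurrences of small order, and in particular nothing about $2^n+5$.

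\begin{example}
The polynomial $X^d-X-1$ has Galois group $S_d$ by work of Osada \cite{Osa}. Hence if $d\geq d_0$ and $u_{n+d}=u_{n+1}+u_n$, with arbitrary integer initial values which are not all zero, then $|u_n|$ is composite for almost all $n$.
\end{example}

\subsubsection{Distribution modulo primes}
It is already a difficult problem to show that a positive proportion of primes divide some term of a given recurrence. For generic recurrences, Roskam \cite{Ros} deduced this from a generalisation of Artin's conjecture, and J\"arviniemi \cite{Jar} proved it under GRH when $d\geq 3$ and the Galois group is $S_d$. For large $d$ the next result removes these hypotheses and gives a stronger conclusion.

\begin{theorem}\label{thm:equi}
There are constants $\varrho_d>0$, for $d\geq d_0$, such that $\varrho_d\to1$ as $d\to\infty$ and the following holds. Let $(u_n)$ be a generic recurrence of order $d$. Then the primes $p$ for which
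\begin{equation}\label{eq:equi}
\max_{a \bmod p}\left|\lim_{N\to\infty}\frac{\#\{n\leq N: u_n\equiv a\bmod p\}}{N}-\frac1p\right|\leq \frac{1}{p^{1+1/25}}
\end{equation}
have lower density at least $\varrho_d$.
\end{theorem}

The idea behind Theorem \ref{thm:equi} is as follows. Suppose that $F \bmod p$ has irreducible factors of several distinct prime degrees $r$. The integers $(p^r-1)/(p-1)$ are pairwise coprime. Thus, for a random index $n$, the corresponding pieces of $u_n \bmod p$ are essentially independent, up to scalars in $\FF_p^*$. Each piece is the trace of a random element of a multiplicative coset in $\FF_{p^r}$. We show that for most $p$ this trace is well spread in $\FF_p$, whatever the size of the coset. The scalars then prevent the pieces from sharing large Fourier coefficients.

\subsection{A sieve for recurrences}

\subsubsection{The main estimate}
Theorem \ref{thm:composite} is a special case of the following result, in which both the primes and the residue classes can be prescribed.

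\begin{theorem}\label{thm:sieve}
Let $(u_n)$ be a generic recurrence of order $d\geq d_0$. Let $L/\QQ$ be a finite Galois extension in which $F$ has no root, let $\tau\in\Gal(L/\QQ)$, and let $\cP$ be the set of primes which are unramified in $L$ with Frobenius conjugate to $\tau$. Then there exists $\kappa>0$ such that, for any choice of $a_p\in\ZZ_p$ for $p\in\cP$, we have
$$
\#\Big\{n\leq N:\ \#\{p\in\cP: v_p(u_n-a_p)=1\}<\kappa\log\log N\Big\}\ll\frac{N}{(\log N)^\kappa}.
$$
\end{theorem}

Two difficulties separate this from Theorem \ref{thm:equi}. The periods modulo different primes have common factors, so the local conditions are not independent. Moreover, we cannot rule out that the period modulo $p^2$ is the same as the period modulo $p$. A similar problem with Wieferich primes is discussed by Bhakta, Loughran, Rydin Myerson and Nakahara \cite{BLRN} for elliptic curves. We get round it by exploiting the carries that occur in addition modulo $p^2$.

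\subsubsection{Applications}
Having control of the exact valuation makes it possible to treat questions of local solubility. Sums of two squares have been studied among the Fibonacci numbers by Ballot and Luca \cite{BaL}, and among the coordinates of points on elliptic curves in \cite{BLRN}. For generic recurrences we have the following.

\begin{theorem}\label{thm:squares}
Let $(u_n)$ be a generic recurrence of order $d\geq d_0$. Then there exists $\kappa>0$ such that
$$
\#\{n\leq N: u_n\text{ is a sum of two squares}\}\ll\frac{N}{(\log N)^\kappa}.
$$
\end{theorem}

More generally, let $\pi:Y\to\PP^1$ be a dominant morphism over $\QQ$, with $Y$ smooth and projective and with geometrically integral generic fibre. In the terminology of \cite{LSS}, the fibre over $\theta\in\overline{\QQ}$ fails to be \emph{pseudo-split} when some element of $\Gal(\overline\QQ/\QQ(\theta))$ moves all of its geometric components of multiplicity one. Loughran and Smeets \cite{LS}, extending work of Serre \cite{Ser}, showed that $0\%$ of the fibres over $\PP^1(\QQ)$ are then everywhere locally soluble. This remains true along the very sparse set of parameters $u_n$.

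\begin{theorem}\label{thm:fibres}
Let $(u_n)$ be a generic recurrence of order $d\geq d_0$. Suppose that the fibre of $\pi$ over some $\theta\in\overline\QQ$ is not pseudo-split. Suppose also that $\theta$ and the geometric components of this fibre are defined over a finite Galois extension $L/\QQ$ in which $F$ has no root. Then there exists $\kappa>0$ such that
$$
\#\{n\leq N: \pi^{-1}(u_n)\text{ has a $\QQ_p$-point for all }p\}\ll\frac{N}{(\log N)^\kappa}.
$$
\end{theorem}

The condition on $L$ is automatic if $L/\QQ$ is soluble, or if $[L:\QQ]<d!/2$.

\subsection*{Layout of the paper}
Two estimates in finite rings are recorded in \S\ref{s:finite}. In \S\ref{s:primes} we single out the primes that we sieve by and show that they are plentiful. The distribution of $u_n$ modulo $p$ and $p^2$ is the subject of \S\ref{s:local}, which ends with the proof of Theorem \ref{thm:equi}. We carry out the sieve in \S\ref{s:sieve}, where the remaining theorems are proved.

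\subsection*{Notation}
The letters $p$ and $\ell$ are reserved for primes. We put $e_m(z)=\exp(2\pi iz/m)$ and write $\Tr$ for the trace from $\FF_{p^r}$ to $\FF_p$. For a random variable $X$ with values in $\FF_p$ or $\ZZ/p^2\ZZ$, its collision probability modulo $p$ is
\begin{equation}\label{eq:col}
\col(X)=\sum_{a\in\FF_p}\Prob(X\equiv a\bmod p)^2=\frac1p\sum_{\xi\in\FF_p}|\Ex\, e_p(\xi X)|^2.
\end{equation}
An integer is \emph{$y$-friable} if none of its prime factors exceeds $y$. Implied constants are absolute in \S\ref{s:finite}. Elsewhere they may depend on $(u_n)$, $L$ and $\pi$, unless we say otherwise.

\section{Subgroups and carries}\label{s:finite}

\subsection{Traces of large subgroups}
We use the following theorem of Bourgain and Chang \cite{BC}. For every $\ve>0$ there exists $\delta>0$, depending only on $\ve$, with this property. Let $q=p^r$ with $r\geq2$, and let $k\mid q-1$ satisfy
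$$
\gcd\Big(k,\frac{q-1}{p^\nu-1}\Big)<\frac{q^{1-\ve}}{p^{\nu}}\qquad\text{for all }\nu\mid r\text{ with }\nu<r.
$$
Then for all $z\in\FF_q^*$ one has
\begin{equation}\label{eq:BC}
\sum_{x\in\FF_q}e_p(\Tr(zx^k))\ll_\ve q^{1-\delta}.
\end{equation}
What matters for us is that $\delta$ does not depend on $r$. (Estimates with explicit constants have been given by Bourgain and Glibichuk \cite{BG}.) We fix a value $\delta\in(0,1)$ which is valid for $\ve=1/8$, and put
$$
R=\max\{17,1/\delta\}.
$$

\begin{lemma}\label{lem:large}
Let $q=p^r$, where $r\geq R$ is prime and $p$ is sufficiently large. Let $H\subset\FF_q^*$ be a subgroup with $\#H\geq q^{1/7}$ and $\gcd(\#H,p-1)=1$. If $z\in\FF_q^*$ and $h$ is uniformly distributed on $H$, then $\col(\Tr(zh))\leq 2/p$.
\end{lemma}

\begin{proof}
Put $k=(q-1)/\#H$ and $\Phi=(q-1)/(p-1)$. Then $\#H\mid\Phi$ and
$$
\gcd(k,\Phi)=\Phi/\#H\leq 2q^{6/7}/p<q^{7/8}/p.
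$$
The map $x\mapsto x^k$ from $\FF_q^*$ to $H$ is $k$-to-one. Hence \eqref{eq:BC} shows that $\Ex\,e_p(\xi\Tr(zh))\ll q^{-\delta}\leq p^{-1}$ for every $\xi\in\FF_p^*$. Now apply \eqref{eq:col}.
\end{proof}

\subsection{Sums modulo \texorpdfstring{$p^2$}{p squared}}
However one chooses representatives for $\FF_p$ in $\ZZ/p^2\ZZ$, a positive proportion of additions produce a carry; see Diaconis, Shao and Soundararajan \cite{DSS}. We need a version of this fact for random variables. The proof uses a device of Hal\'asz \cite{Hal}, in which one forms sumsets of the set of large Fourier coefficients.

\begin{lemma}\label{lem:carry}
Let $p\geq 11$ and let $Y_1,Y_2,Y_3$ be independent random variables in $\ZZ/p^2\ZZ$, with $\col(Y_i)\leq 1.001/p$ for each $i$. Put $Y=Y_1+Y_2+Y_3$. Then for every $a\in\ZZ/p^2\ZZ$ we have
$$
\Prob(Y\equiv a\bmod p,\ Y\neq a)\geq 0.003/p.
$$
\end{lemma}

\begin{proof}
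Let $\phi_i(\xi)=\Ex\, e_{p^2}(\xi Y_i)$ for $\xi\in\ZZ/p^2\ZZ$, and let $Y_i'$ be an independent copy of $Y_i$. For any integer $b$, orthogonality gives
\begin{equation}\label{eq:class}
\sum_{\xi\equiv b\bmod p}|\phi_i(\xi)|^2=p\,\Ex\Big(e_{p^2}(b(Y_i-Y_i'))\mathbf{1}_{Y_i\equiv Y_i'\bmod p}\Big)\leq 1.001.
\end{equation}
Take $b=0$ and separate the term $\xi=0$, which equals $1$. Fourier inversion and Cauchy's inequality then yield
\begin{equation}\label{eq:modp}
\Prob(Y\equiv a\bmod p)\geq 0.999/p.
\end{equation}

Let $\cS$ consist of $0$ and the units $\xi\in\ZZ/p^2\ZZ$ for which $1-|\phi_3(\xi)|^2\leq 1/50$. We have
$$
1-|\phi_3(\xi)|^2=2\,\Ex\sin^2\big(\pi\xi(Y_3-Y_3')/p^2\big),
$$
so the square root of the left hand side is subadditive in $\xi$, by Minkowski's inequality. It follows that $|\phi_3|^2\geq 1/2$ on the five-fold sumset $5\cS$. Summing \eqref{eq:class} over $b \bmod p$, we deduce that $\#(5\cS)\leq 2.002p$.

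Chowla's theorem \cite[Thm.~2.1]{Nat} states that $\#(A+B)\geq\min\{m,\#A+\#B-1\}$ for non-empty sets $A,B\subset\ZZ/m\ZZ$, provided that $0\in B$ and the other elements of $B$ are units. Thus $\#(5\cS)\geq\min\{p^2,5\#\cS-4\}$, whence $\#\cS\leq p/2$. At least half of the classes modulo $p$ are therefore disjoint from $\cS$. These classes consist of units, and so $|\phi_3|<0.99$ on them. Applying Cauchy's inequality and \eqref{eq:class} to $\phi_1\phi_2$ on each class, we find that
$$
\Prob(Y=a)\leq\frac1{p^2}\sum_{\xi}|\phi_1(\xi)\phi_2(\xi)\phi_3(\xi)|\leq\frac{1.001\times0.995}{p}<\frac{0.996}{p}.
$$
The lemma follows on subtracting this from \eqref{eq:modp}.
\end{proof}

\section{Choosing the primes}\label{s:primes}

\subsection{Admissible permutations}
We first describe the Frobenius elements to which our argument applies.

\begin{definition}
A permutation $\sigma\in S_d$ is \emph{admissible} if it has six distinct cycles $C_1,\dots,C_6$, of prime lengths $r_1,\dots,r_6\geq R$, such that $C_i$ is the only cycle of $\sigma$ whose length is divisible by $r_i$, for each $i$.
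\end{definition}

\begin{lemma}\label{lem:perm}
The proportion of admissible permutations in $S_d$ tends to $1$ as $d\to\infty$.
\end{lemma}

\begin{proof}
In a uniformly random permutation, the expected number of cycles of length $k\leq d$ is $1/k$. The expected number of ordered pairs of distinct cycles of lengths $k$ and $l$ is $1/(kl)$ if $k+l\leq d$, and is $0$ otherwise. Let $\mathcal{R}$ be the set of primes in $((\log d)^2,d/2]$. The number of cycles with length in $\mathcal{R}$ has mean and variance both equal to $\sum_{r\in\mathcal{R}}1/r$, which tends to infinity. By Chebyshev's inequality there are at least six such cycles with probability $1-o(1)$. The probability that the length of one of them divides the length of another cycle is at most
\[
\sum_{r\in\mathcal{R}}\sum_{k\leq d}\frac{1}{kr^2}\ll\frac1{\log d}.\qedhere
\]
\end{proof}

We fix $d_0\geq5$ so that more than half of $S_d$ is admissible whenever $d\geq d_0$. Both cosets of $A_d$ then contain admissible permutations.

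\subsection{The roots}
From now on $(u_n)$ is a generic recurrence of order $d\geq d_0$, and $D=d!$. Let $\alpha_1,\dots,\alpha_d$ be the roots of $F$, let $K$ be the field they generate, and view $G=\Gal(K/\QQ)$ as a subgroup of $S_d$. There are unique $c_j\in K$ such that
\begin{equation}\label{eq:binet}
u_n=c_1\alpha_1^n+\dots+c_d\alpha_d^n.
\end{equation}
Uniqueness implies that $\sigma(c_j)=c_{\sigma(j)}$ for $\sigma\in G$. As $G$ is transitive, none of the $c_j$ vanishes. For $\ba\in\ZZ^d$ we write $\bal^{\ba}=\prod_j\alpha_j^{a_j}$, and we let $G$ permute the coordinates so that $\sigma(\bal^\ba)=\bal^{\sigma\ba}$. Put
$$
\Lambda=\{\ba\in\ZZ^d: a_1+\dots+a_d=0\}.
$$

\begin{lemma}\label{lem:indep}
If $\ba\in\Lambda$ is non-zero then $\bal^\ba$ is not a root of unity.
\end{lemma}

\begin{proof}
The vectors in $\Lambda$ which give roots of unity form a $G$-stable subgroup. The representation $\Lambda\otimes\QQ$ is irreducible, because $G$ is doubly transitive. Hence this subgroup is either zero or of finite index. In the latter case $\alpha_1^m=\dots=\alpha_d^m$ for some $m\geq1$. The common value is rational, so that $G$ is soluble. This is impossible for $d\geq5$.
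\end{proof}

Until the end of \S\ref{ss:prop} we fix an admissible $\sigma\in G$, together with cycles $C_1,\dots,C_6$ as in the definition. Let $\cP_\sigma$ be the set of primes $p$ which are unramified in $K$ with Frobenius conjugate to $\sigma$, and above which all the $\alpha_j$ and $c_j$ are units. For each $p\in\cP_\sigma$ we choose a prime $\fp\mid p$ of $K$ whose Frobenius element is $\sigma$. If $j$ lies in a cycle of length $k$, then the reductions of $\alpha_j$ and $c_j$ modulo $\fp$ belong to $\FF_{p^k}^*$.

\subsection{Traces of small subgroups}\label{ss:small}
Let $C$ be one of the six cycles, let $r$ be its length, and fix $j\in C$. For $p\in\cP_\sigma$, write $\alpha,c\in\FF_{p^r}^*$ for the reductions of $\alpha_j,c_j$, and put
$$
\Gamma_p=\langle\alpha^{p-1}\rangle\subset\FF_{p^r}^*.
$$
We say that $p$ is \emph{good for $C$} if either $\#\Gamma_p\geq p^{r/6}$, or else
\begin{equation}\label{eq:good}
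\col\big(\Tr(c\alpha^b\gamma)\big)\leq p^{-0.8}\qquad\text{for all integers }0\leq b<r,
\end{equation}
where $\gamma$ is uniformly distributed on $\Gamma_p$.

The next result is the heart of the paper. When $\Gamma_p$ is small, all of its elements lift to algebraic numbers of small height. We can then bound collisions on average over $p$ by counting the prime factors of differences, in the way that Matthews \cite{Mat} bounds the orders of finitely generated groups modulo $p$.

\begin{proposition}\label{prop:small}
The number of $p\in\cP_\sigma\cap(x,2x]$ which are not good for $C$ is $O(x^{0.99})$.
\end{proposition}

We may treat each of the $r$ values of $b$ separately. Let $\Lambda_C$ be the lattice of vectors in $\Lambda$ which are supported on $C$. It has rank $r-1$. For $\ba\in\Lambda_C$ we define
$$
\Theta(\ba)=\sum_{k=0}^{r-1}\sigma^k(c_j\alpha_j^b)\,\bal^{\sigma^k\ba}\in K.
$$
We begin by checking that there are few collisions in characteristic zero.

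\begin{lemma}\label{lem:unit}
Uniformly in $t\in K$, there are $O(1)$ vectors $\ba\in\Lambda_C$ with $\Theta(\ba)=t$.
\end{lemma}

\begin{proof}
We use the theorem of Evertse, Schlickewei and Schmidt \cite[Thm.~1.1]{ESS}. Given non-zero complex numbers $w_1,\dots,w_s$ and a subgroup of $(\mathbb{C}^*)^s$ of finite rank, it bounds the number of solutions of $w_1x_1+\dots+w_sx_s=1$ in the subgroup which have no vanishing subsum. The bound depends only on $s$ and the rank.

Suppose that $\Theta(\ba)=t\neq0$, and take a minimal set of terms of $\Theta(\ba)$ with sum $t$. It has no vanishing subsum. The theorem shows that, for some $k$, the number $\bal^{\sigma^k\ba}$ lies in a set of size $O(1)$ which depends only on $t$. By Lemma \ref{lem:indep}, this number and $k$ determine $\ba$.

If $t=0$, take a minimal non-empty set of terms with sum $0$. It has at least two elements, and we divide through by the negative of one of them. This time we find that $\bal^{(\sigma^k-\sigma^l)\ba}$ lies in a set of size $O(1)$, for some $0\leq k,l<r$ with $k\neq l$. Since $r$ is prime, $\sigma^{k-l}$ is transitive on $C$. Thus $\sigma^k-\sigma^l$ is injective on $\Lambda_C$, and we conclude as before.
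\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:small}]
We may assume that $x$ is large. Let $\mathcal{E}$ be the set of $p\in\cP_\sigma\cap(x,2x]$ with $\#\Gamma_p<p^{r/6}$. Put $B=\lfloor x^{0.19}\rfloor$ and
$$
\cB=\{\ba\in\Lambda_C:|\ba|\leq B\},
$$
where $|\cdot|$ is the supremum norm. Then $\#\cB\asymp B^{r-1}$.

Let $p\in\mathcal{E}$ and $m=\#\Gamma_p$. The roots indexed by $C$ reduce to $\alpha,\alpha^p,\dots,\alpha^{p^{r-1}}$. Hence $\ba\mapsto\bal^\ba\bmod\fp$ is a homomorphism from $\Lambda_C$ onto $\Gamma_p$, whose kernel is stable under $\sigma$. If $\ba$ maps to $\gamma$, then $\Theta(\ba)$ reduces to $\Tr(c\alpha^b\gamma)$.

By the pigeonhole principle the kernel contains a vector $\bv\neq\mathbf{0}$ with
$$
|\bv|\ll m^{1/(r-1)}\ll x^{0.18},
$$
where we have used $r\geq17$. The $r$th cyclotomic polynomial is irreducible, so the vectors $\sigma^k\bv$ span $\Lambda_C\otimes\QQ$. They all lie in the kernel and have the same norm. It follows that every element of $\Gamma_p$ has a preimage of norm $O(x^{0.18})$, and so of norm at most $B/2$.

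Some element of $\Gamma_p$ has $\gg B^{r-1}/m$ preimages of norm at most $B/2$. Translating these by the short preimages just found, we see that every element of $\Gamma_p$ has $\gg\#\cB/m$ preimages in $\cB$. Therefore
\begin{equation}\label{eq:lift}
\col\big(\Tr(c\alpha^b\gamma)\big)\ll\frac{\#\{(\ba,\ba')\in\cB^2:\Theta(\ba)\equiv\Theta(\ba')\bmod\fp\}}{(\#\cB)^2}.
\end{equation}

We now sum over $p\in\mathcal{E}$. Lemma \ref{lem:unit} shows that only $O(\#\cB)$ pairs satisfy $\Theta(\ba)=\Theta(\ba')$. To handle the others, fix a positive integer $A$ such that $Ac_i$ and $A/\alpha_i$ are algebraic integers for $1\leq i\leq d$. Then $A^{rB+1}(\Theta(\ba)-\Theta(\ba'))$ is a non-zero algebraic integer, whose norm has absolute value at most $\exp(O(B))$. Such a pair is thus counted in \eqref{eq:lift} for $O(B)$ primes $p$. We obtain
$$
\sum_{p\in\mathcal{E}}\col\big(\Tr(c\alpha^b\gamma)\big)\ll\frac{x}{B^{r-1}}+B\ll x^{0.19}.
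$$
At most $O(x^{0.99})$ of the summands can exceed $p^{-0.8}$, as required.
\end{proof}

\subsection{Regular primes}
Two further conditions on $p$ will be needed. For $1\leq i\leq6$ and $1\leq k\leq3$, put
$$
\nu_i=\prod_{j\in C_i}\alpha_j,\qquad \beta_k=\frac{\nu_{2k}^{\,r_{2k-1}}}{\nu_{2k-1}^{\,r_{2k}}}.
$$
Each $\beta_k$ is fixed by $\sigma$, and so reduces into $\FF_p^*$. It is not a root of unity, by Lemma \ref{lem:indep}.

\begin{definition}\label{def:regular}
Let $0<\ve\leq1/4$. A prime $p\in\cP_\sigma$ is \emph{$\ve$-regular} if
\begin{enumerate}
\item it is good for each of $C_1,\dots,C_6$;
\item each $\beta_k$ has order at least $p^{0.49}$ modulo $\fp$;
\item every $p^\ve$-friable divisor of $p^D-1$ is at most $p^{0.01}$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:regular}
If $x$ is sufficiently large in terms of $\ve$, then the number of $p\in\cP_\sigma\cap(x,2x]$ which are not $\ve$-regular is $O(\ve x/\log x)$. The implied constant is independent of $\ve$.
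\end{lemma}

\begin{proof}
Condition (1) fails for $O(x^{0.99})$ primes, by Proposition \ref{prop:small}. If (2) fails then $\fp$ divides $\beta_k^m-1$ for some $k$ and some $1\leq m\leq(2x)^{0.49}$. This number is non-zero and has $O(m)$ prime divisors, so (2) fails for $O(x^{0.98})$ primes.

For (3), note that $X^D\equiv1$ has at most $2D$ solutions modulo any prime power. We first discard those $p$ for which $p^D-1$ is divisible by a prime power $\ell^k>x^{1/2}$ with $\ell\leq(2x)^\ve$. Considering the least such $k$ for each $\ell$, we see that there are $O(x^{3/4})$ of them. For the remaining $p$, let $s(p)$ be the largest $p^\ve$-friable divisor of $p^D-1$. The Brun--Titchmarsh inequality gives
$$
\sum_p\log s(p)\ll\sum_{\ell\leq(2x)^\ve}\ \sum_{\substack{k\geq1\\ \ell^k\leq x^{1/2}}}\frac{x\log\ell}{\varphi(\ell^k)\log x}\ll\ve x.
$$
Hence $s(p)>p^{0.01}$ for $O(\ve x/\log x)$ of these primes.
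\end{proof}

\section{Recurrences in fixed residue classes}\label{s:local}

Let $p\in\cP_\sigma$. If $j$ lies in a cycle of length $k$, then the order of $\alpha_j$ modulo $\fp$ divides $p^k-1$, and its order modulo $\fp^2$ divides $p(p^k-1)$. In view of \eqref{eq:binet}, it follows that
\begin{equation}\label{eq:period}
\begin{aligned}
&u_n\bmod p&&\text{depends only on }n\bmod (p^D-1),\\
&u_n\bmod p^2&&\text{depends only on }n\bmod p(p^D-1).
\end{aligned}
\end{equation}
We may therefore regard $\alpha_j^n\bmod\fp^2$ and $u_n\bmod p^2$ as functions of $n\in\widehat\ZZ=\prod_\ell\ZZ_\ell$. In particular, the condition $v_p(u_n-a)=1$ makes sense for $n\in\widehat\ZZ$. We give $\widehat\ZZ$ its Haar probability measure.

We write $\Prob_y$ and $\Ex_y$ for probability and expectation when the components of $n$ at the primes $\ell\leq y$ are held fixed. All of our estimates are uniform in the values of these components. The main result of this section is as follows.

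\begin{proposition}\label{prop:local}
Let $p$ be a sufficiently large $\ve$-regular prime, let $D\leq y\leq p^\ve$ and let $a\in\ZZ_p$. Then
\begin{align}
\big|p\,\Prob_y(u_n\equiv a\bmod p)-1\big|&\leq p^{-0.04},\label{eq:L1}\\
\Prob_y\big(v_p(u_n-a)=1\big)&\geq 0.001/p.\label{eq:L2}
\end{align}
Furthermore, if $g\geq 1$ has no prime factor $\ell\leq y$ and $w\in\ZZ$, then
\begin{equation}\label{eq:L3}
\Prob_y(u_n\equiv a\bmod p\mid n\equiv w\bmod g)\leq\min\Big\{\frac{2g}{p},\frac{g^{1/6}}{p^{0.39}},1\Big\}.
\end{equation}
\end{proposition}

\subsection{Splitting the index}
Put $r_0=1$. For $0\leq i\leq6$, let $\cL_i$ be the set of primes $\ell>y$, with $\ell\neq p$, modulo which $p$ has order $r_i$. These sets are pairwise disjoint. Write
$$
n=n'+n_0+n_1+\dots+n_6,
$$
where $n_i\in\widehat\ZZ$ has the same components as $n$ at the primes of $\cL_i$ and vanishes at all other primes. The eight summands are independent. The components at $\ell\leq y$ belong to $n'$, so it suffices to prove \eqref{eq:L1} and \eqref{eq:L2} with $n'$ held fixed. We do this from now on.

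For $1\leq i\leq 6$ put $\Phi_i=(p^{r_i}-1)/(p-1)$. Since $\Phi_i\equiv r_i\bmod (p-1)$, we have
\begin{equation}\label{eq:gcd}
\gcd(\Phi_i,p-1)\mid r_i.
\end{equation}
As $y\geq D\geq r_i$, it follows that $\cL_i$ is precisely the set of prime factors of $\Phi_i$ which exceed $y$.

Let $1\leq i\leq 6$. If $j\notin C_i$, then the length $k$ of the cycle containing $j$ is not a multiple of $r_i$. No prime of $\cL_i$ then divides $p(p^k-1)$, and so $\alpha_j^{n_i}\equiv1\bmod\fp^2$.

If $j\in C_i$, then the order of $\alpha_j^{n_0}$ modulo $\fp^2$ divides $p(p-1)\Phi_i$ and is composed of primes in $\cL_0$. Hence it divides $p-1$. All solutions of $X^{p-1}\equiv1\bmod\fp^2$ lie in $\ZZ/p^2\ZZ$, by Hensel's lemma, and so they are fixed by $\sigma$. Thus
$$
\lambda_i=\alpha_j^{n_0}\bmod\fp^2
$$
is a unit of $\ZZ/p^2\ZZ$ which does not depend on the choice of $j\in C_i$.

On inserting these facts into \eqref{eq:binet}, we arrive at the decomposition
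\begin{equation}\label{eq:split}
u_n\equiv\lambda_1X_1+\dots+\lambda_6X_6+Z\bmod p^2,\qquad X_i=\sum_{j\in C_i}c_j\alpha_j^{n'+n_i}\bmod\fp^2,
\end{equation}
where $Z$ is the contribution from the other cycles. Here $X_i$ is a function of $n_i$, while $\lambda_1,\dots,\lambda_6$ and $Z$ are functions of $n_0$. Each of $X_1,\dots,X_6,Z$ is the reduction of a $\fp$-integral element of $K$ which is fixed by $\sigma$. Since $\sigma$ generates the decomposition group of $\fp$, they all take values in $\ZZ/p^2\ZZ$.

\subsection{The individual terms}
We next bring together our two estimates for traces.

\begin{lemma}\label{lem:flat}
We have $\col(X_i)\leq p^{-0.78}$ for $1\leq i\leq 6$.
\end{lemma}

\begin{proof}
We use the notation of \S\ref{ss:small} for the cycle $C_i$, and put $q=p^{r}$. The element $h=\alpha^{n_i}$ is uniformly distributed on the largest subgroup $H\subset\langle\alpha\rangle$ whose order is composed of primes in $\cL_i$. We have
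$$
X_i\equiv\Tr(c\alpha^{n'}h)\bmod p.
$$
The order of $H$ is coprime to $p-1$, so $H\subset\Gamma_p$. Since $\#\Gamma_p$ divides $\Phi_i$, the index $[\Gamma_p:H]$ is a $y$-friable divisor of $p^D-1$. It is therefore at most $p^{0.01}$.

If $\#\Gamma_p\geq q^{1/6}$ then $\#H\geq q^{1/7}$, and the result follows from Lemma \ref{lem:large}. Otherwise \eqref{eq:good} holds. By \eqref{eq:gcd}, every integer has the form $b+k(p-1)+l\Phi_i$ with $0\leq b<r$ and $k,l\in\ZZ$. As $\alpha^{\Phi_i}\in\FF_p^*$, we may write $\alpha^{n'}=z\alpha^b\gamma_0$ with $z\in\FF_p^*$ and $\gamma_0\in\Gamma_p$. The factor $z$ has no effect on collisions. Enlarging the coset $\gamma_0H$ to the whole of $\Gamma_p$, we obtain
\[
\col(X_i)\leq[\Gamma_p:H]^2\,p^{-0.8}\leq p^{-0.78}.\qedhere
\]
\end{proof}

\subsection{Averaging over the scalars}
Put $\psi_i(\xi)=\Ex\,e_p(\xi X_i)$ for $\xi\in\FF_p$. Lemma \ref{lem:flat} and \eqref{eq:col} give
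\begin{equation}\label{eq:parseval}
\sum_{\xi\in\FF_p}|\psi_i(\xi)|^2\leq p^{0.22}.
\end{equation}
We group the terms of \eqref{eq:split} in pairs. For $1\leq k\leq 3$, let
$$
Y_k=\lambda_{2k-1}X_{2k-1}+\lambda_{2k}X_{2k},\qquad
\Delta_k=\sum_{\xi\in\FF_p^*}|\psi_{2k-1}(\lambda_{2k-1}\xi)|^2\,|\psi_{2k}(\lambda_{2k}\xi)|^2.
$$
Note that $\Delta_k$ is a function of $n_0$. Conditionally on $n_0$, the variables $Y_1,Y_2,Y_3$ are independent and $\col(Y_k)=(1+\Delta_k)/p$.

\begin{lemma}\label{lem:scalars}
We have $\Ex\,\Delta_k\leq p^{-0.04}$ for $1\leq k\leq3$.
\end{lemma}

\begin{proof}
Let $\lambda=\lambda_{2k}/\lambda_{2k-1}\bmod p$. The map $n_0\mapsto\lambda$ is a homomorphism, so $\lambda$ is uniformly distributed on a subgroup $V\subset\FF_p^*$. Since $\nu_i^{n_0}\equiv\lambda_i^{r_i}\bmod\fp$, we have
$$
\beta_k^{n_0}\equiv\lambda^{r_{2k-1}r_{2k}}\bmod\fp.
$$
The order of $\beta_k$ modulo $\fp$ divides $p-1$. The number of values taken by the left hand side is thus the quotient of this order by its largest $y$-friable divisor. Conditions (2) and (3) of Definition \ref{def:regular} now show that $\#V\geq p^{0.48}$. After a change of variables, \eqref{eq:parseval} yields
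\[
\Ex\,\Delta_k=\sum_{\xi\in\FF_p^*}|\psi_{2k-1}(\xi)|^2\,\frac1{\#V}\sum_{\lambda\in V}|\psi_{2k}(\lambda\xi)|^2\leq\frac{p^{0.44}}{\#V}\leq p^{-0.04}.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{prop:local}}\label{ss:prop}
By \eqref{eq:split}, Fourier inversion and Cauchy's inequality, we have
$$
\big|p\,\Prob(u_n\equiv a\bmod p\mid n_0)-1\big|\leq(\Delta_1\Delta_2)^{1/2}\leq\tfrac12(\Delta_1+\Delta_2).
$$
We obtain \eqref{eq:L1} on averaging over $n_0$ and using Lemma \ref{lem:scalars}.

For large $p$, the same lemma and Markov's inequality show that $\max_k\Delta_k\leq0.001$ with probability at least $1/2$. For any such $n_0$ we apply Lemma \ref{lem:carry}, with $a-Z$ in place of $a$. This gives \eqref{eq:L2}.

The first bound in \eqref{eq:L3} follows from \eqref{eq:L1}, because the event $n\equiv w\bmod g$ has probability $1/g$. The third is trivial. For the second, let $g_i$ be the largest divisor of $g$ composed of primes in $\cL_i$. There exists $1\leq i\leq6$ such that $g_i\leq g^{1/6}$. Fix all the components of $n$ outside $\cL_i$. What remains of the condition $n\equiv w\bmod g$ is an event of probability $1/g_i$, while $u_n\equiv a\bmod p$ prescribes the value of $X_i\bmod p$. The conditional probability is therefore at most $g_i\col(X_i)^{1/2}$, and we conclude by Lemma \ref{lem:flat}. \qed

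\subsection{Proof of Theorem \ref{thm:equi}}
By \eqref{eq:period}, the limit in \eqref{eq:equi} is the Haar measure of the set of $n\in\widehat\ZZ$ with $u_n\equiv a\bmod p$. Take $y=D$ in \eqref{eq:L1} and average over the fixed components. We see that \eqref{eq:equi} holds for all large $\ve$-regular primes, for any admissible $\sigma\in G$ and any $0<\ve\leq 1/4$.

Let $\varrho$ be the proportion of admissible elements in $G$. By Lemma \ref{lem:regular} and the Chebotarev density theorem, the primes satisfying \eqref{eq:equi} have lower density at least $\varrho-O(\ve)$. Since $\ve$ is arbitrary, they have lower density at least $\varrho$. Finally, let $\eta_d<1/2$ be the proportion of permutations in $S_d$ which are not admissible. Then $\varrho\geq1-2\eta_d$, and Lemma \ref{lem:perm} allows us to take $\varrho_d=1-2\eta_d$. \qed

\section{The sieve and its applications}\label{s:sieve}

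\subsection{Proof of Theorem \ref{thm:sieve}}
Since $F$ has no root in $L$, the group $\Gal(K/K\cap L)$ is a non-trivial normal subgroup of $G$. It therefore contains $A_d$. The elements of $G$ which agree with $\tau$ on $K\cap L$ form a coset of this subgroup, and so one of them, say $\sigma$, is admissible. There is an element of $\Gal(KL/\QQ)$ which restricts to both $\sigma$ and $\tau$. By the Chebotarev density theorem, $\cP\cap\cP_\sigma$ has positive density.

Let $\cQ$ be the set of $\ve$-regular primes in $\cP\cap\cP_\sigma$. Using Lemma \ref{lem:regular}, we fix $\ve$ so small that $\cQ$ contains $\gg x/\log x$ primes in $(x,2x]$ for all large $x$. Implied constants may now depend on $\ve$. Put $\cQ(x)=\cQ\cap(x,x^{1.05}]$, so that
\begin{equation}\label{eq:mass}
\sum_{p\in\cQ(x)}\frac1p\asymp1
\end{equation}
for large $x$. We first study the primes in a single such range, by means of the function
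$$
S_x(n)=\#\{p\in\cQ(x): v_p(u_n-a_p)=1\}.
$$

\begin{lemma}\label{lem:moments}
There are constants $0<b_1\leq1\leq b_2$ such that, for all large $x$ and with $y=x^\ve$, we have
$$
\Ex_y\,S_x\geq b_1\qquad\text{and}\qquad\Ex_y\,S_x^2\leq b_2.
$$
\end{lemma}

\begin{proof}
The first bound follows from \eqref{eq:L2} and \eqref{eq:mass}. For the second, let $E_p$ be the event $u_n\equiv a_p\bmod p$. Then $\Prob_y(E_p)\leq2/p$, by \eqref{eq:L1}, and
$$
\Ex_y\,S_x^2\leq\sum_{p,p'\in\cQ(x)}\Prob_y(E_p\cap E_{p'}).
$$

Let $M_p$ be the largest divisor of $p^D-1$ with no prime factor $\ell\leq y$. By \eqref{eq:period}, once the components at $\ell\leq y$ are fixed, $E_p$ depends only on $n\bmod M_p$. Put $g=\gcd(M_p,M_{p'})$. The Chinese remainder theorem shows that $n\bmod M_p$ and $n\bmod M_{p'}$ are independent conditionally on $n\bmod g$. Writing $\rho(p,g)$ for the right hand side of \eqref{eq:L3}, we deduce that $\Prob_y(E_p\cap E_{p'})\leq2\rho(p,g)/p'$. Hence
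\begin{equation}\label{eq:second}
\Ex_y\,S_x^2\leq\sum_{p'\in\cQ(x)}\frac{2}{p'}\sum_{g\mid M_{p'}}T(g),\qquad\text{where}\quad
T(g)=\sum_{\substack{p\in\cQ(x)\\ p^D\equiv1\bmod g}}\rho(p,g).
\end{equation}

The integer $M_{p'}$ has at most $2D/\ve$ prime factors, counted with multiplicity. Thus it has $O(1)$ divisors $g$. For each of them $g/\varphi(g)\ll1$, and the congruence $p^D\equiv1\bmod g$ confines $p$ to $O(1)$ reduced residue classes. We claim that $T(g)\ll1$, and we distinguish three ranges.

If $g\leq x^{0.9}$, we use $\rho(p,g)\leq2g/p$. By the Brun--Titchmarsh inequality and partial summation, the sum of $1/p$ over the primes in $(x,x^{1.05}]$ belonging to one reduced class modulo $g$ is $O(1/\varphi(g))$. Thus $T(g)\ll g/\varphi(g)\ll1$.

If $x^{0.9}<g\leq x^{1.05}$, then $T(g)$ has $O(x^{0.15})$ terms. Each is at most $g^{1/6}p^{-0.39}\leq x^{0.175-0.39}$, so that $T(g)\ll x^{-0.065}$.

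If $g>x^{1.05}$, then $T(g)$ has $O(1)$ terms, each of which is at most $1$.

This proves the claim, and the lemma follows from \eqref{eq:mass} and \eqref{eq:second}.
\end{proof}

We now combine many widely spaced ranges, using a product of quadratic weights in the manner of Selberg. Let $A=2D/\ve$, fix a large $x_1$, and put $x_{j+1}=x_j^A$ for $j\geq1$. With $t=b_1/b_2\leq 1$, define
$$
W_j(n)=\frac{1+(1-tS_{x_j}(n))^2}{2}=1-tS_{x_j}(n)+\frac{t^2}{2}S_{x_j}(n)^2.
$$
Then $W_j\geq1/2$ everywhere, and $W_j=1$ wherever $S_{x_j}=0$. For $y=x_j^\ve$, Lemma \ref{lem:moments} gives
$$
\Ex_y\,W_j\leq\vartheta,\qquad\text{where}\quad\vartheta=1-\frac{b_1^2}{2b_2}\in(0,1).
$$
If $i<j$ and $p\in\cQ(x_i)$, then all prime factors of $p(p^D-1)$ are at most $x_i^{2D}\leq x_j^\ve$. By \eqref{eq:period}, the functions $W_1,\dots,W_{j-1}$ therefore depend only on the components which are held fixed in $\Ex_y$. Writing $W=W_1\cdots W_J$, we conclude by induction that
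\begin{equation}\label{eq:EW}
\Ex\,W\leq\vartheta^J.
\end{equation}

It remains to pass from $\widehat\ZZ$ to the integers $1\leq n\leq N$. Expand $W$ as a linear combination of products of the indicator functions of the events $v_p(u_n-a_p)=1$. Each product involves at most two primes from each $\cQ(x_j)$. Since $x_1\cdots x_J\leq x_J^2$, it has period at most
$$
\prod_{j\leq J}x_j^{4(D+1)}\leq x_J^{8D+8}.
$$
The sum of the absolute values of the coefficients is at most $\prod_{j\leq J}(1+\#\cQ(x_j))^2\leq x_J^8$. Hence \eqref{eq:EW} implies that
$$
\sum_{n\leq N}W(n)\leq\vartheta^JN+x_J^{8D+16}.
$$

We may assume that $N$ is large. Take $J$ maximal subject to $x_J^{8D+16}\leq N^{1/2}$, so that $J=(\log\log N)/\log A+O(1)$. Defining $\kappa>0$ by $\vartheta=A^{-2\kappa}$, we obtain
$$
\sum_{n\leq N}W(n)\ll\frac{N}{(\log N)^{2\kappa}}.
$$
Suppose that fewer than $\kappa\log\log N$ primes $p\in\cP$ satisfy $v_p(u_n-a_p)=1$. The sets $\cQ(x_j)$ are disjoint, so fewer than $\kappa\log\log N$ of the factors $W_j(n)$ differ from $1$. Thus $W(n)\geq2^{-\kappa\log\log N}\geq(\log N)^{-\kappa}$. As $W$ is positive, there are $O(N/(\log N)^\kappa)$ such $n\leq N$. \qed

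\subsection{Proof of Theorems \ref{thm:composite} and \ref{thm:squares}}
The second assertion of Theorem \ref{thm:composite} is Theorem \ref{thm:sieve} with $L=\QQ$ and $a_p=0$. It implies the first as soon as $\kappa\log\log N\geq2$.

For Theorem \ref{thm:squares} we take $L=\QQ(\sqrt{-1})$, with $\tau$ non-trivial and $a_p=0$. Then $\cP$ consists of the primes $p\equiv3\bmod4$, and no such prime divides a sum of two squares exactly once. \qed

\subsection{Proof of Theorem \ref{thm:fibres}}
We use the criterion for local insolubility of Loughran and Smeets \cite[Thm.~2.8]{LS}, in the form recorded by Browning and Loughran \cite[\S3.3]{BrL}. When the base is $\PP^1$ it reads as follows. Let $T$ be a finite set of closed points outside which $\pi$ is smooth, and spread $\pi$ out to a proper morphism over $\ZZ[1/m]$, for a suitable $m$. Let $p$ be sufficiently large and let $z\in\PP^1(\QQ)$. Suppose that $z$ meets the closure of $T$ transversely above $p$, and that the fibre over $z\bmod p$ has no geometrically irreducible component of multiplicity one. Then $\pi^{-1}(z)$ has no $\QQ_p$-point.

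We choose $T$ to contain the closed point defined by $\theta$. By hypothesis there exists $\tau\in\Gal(L/\QQ)$ which fixes $\theta$ and moves every geometric component of multiplicity one of $\pi^{-1}(\theta)$. Let $\cP$ be the corresponding set of primes. For large $p\in\cP$, choose a prime $\mathfrak{q}\mid p$ of $L$ with Frobenius element $\tau$. Since $\tau$ fixes $\theta$, the image of $\theta$ in the completion $L_{\mathfrak{q}}$ is an element $a_p\in\ZZ_p$. For the finitely many other $p\in\cP$ we put $a_p=0$.

When $p$ is large, reduction modulo $\mathfrak{q}$ gives a bijection between the geometric components of the fibres over $\theta$ and over $a_p\bmod p$. It preserves multiplicities and identifies the action of $\tau$ with that of Frobenius. Hence the latter fibre has no geometrically irreducible component of multiplicity one. Moreover, the closure of $T$ is \'etale over $\ZZ_p$, and so it has the equation $X-a_p=0$ near $a_p\bmod p$. Thus $u_n$ meets it transversely at this point when $v_p(u_n-a_p)=1$.

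It follows that if $\pi^{-1}(u_n)$ has a $\QQ_p$-point for all $p$, then $v_p(u_n-a_p)=1$ for only $O(1)$ primes $p\in\cP$. An application of Theorem \ref{thm:sieve} completes the proof. \qed

\end{document}
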